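\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eqdf}{\stackrel{\mathrm{def}}{=}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\title{The bass notes of high dimensional hyperbolic manifolds with positive first Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that a closed hyperbolic manifold of dimension $n\geq64$ with positive first Betti number has spectral gap less than $16n$. In particular, for $n\geq66$ such manifolds cannot have near optimal spectral gaps.
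{\footnotesize\tableofcontents}
\end{abstract}

\section{Introduction}

\begin{thm}\label{thm:main}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq64$. If $b_1(M)>0$, then
\[
\lambda_1(M)<16n.
\]
\end{thm}

We write $b_1(M)$ for the first Betti number and $\lambda_1(M)$ for the smallest positive eigenvalue of the Laplacian on functions, the \emph{bass note} of $M$ in the language of Sarnak \cite{Sarnak}. The theorem assumes nothing about volume, injectivity radius or arithmeticity.

The spectrum of $\HH^n$ begins at $\frac{(n-1)^2}{4}$. The problem behind Theorem \ref{thm:main} is whether there are closed hyperbolic $n$-manifolds $M_i$ with
\begin{equation}\label{eq:optimal}
\vol(M_i)\to\infty,\qquad\lambda_1(M_i)\to\frac{(n-1)^2}{4}.
\end{equation}
Such a sequence is said to have \emph{near optimal spectral gap}. The following facts place the theorem.

\underline{0.} By Cheng's comparison theorem \cite{Cheng}, $\limsup\lambda_1(M_i)\leq\frac{(n-1)^2}{4}$ whenever $\vol(M_i)\to\infty$. As far as we know, no better bound was available in high dimension under the hypothesis $b_1>0$.

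\underline{1.} For $n=2$, Hide and Magee \cite{HM} proved that (\ref{eq:optimal}) can be achieved, and there $b_1(M_i)\to\infty$. For $n=3$, Magee and Thomas \cite[Conj. 1.5]{MT} conjectured that it can be achieved; see \cite{HPRT} for progress.

\underline{2.} We have $16n<\frac{(n-1)^2}{4}$ for $n\geq66$. So in these dimensions (\ref{eq:optimal}) is \underline{impossible} for manifolds with $b_1>0$, and the shortfall is a factor of order $n$. Cheeger's inequality also shows that their Cheeger constants are less than $8\sqrt n$, while that of $\HH^n$ is $n-1$.

\underline{3.} The linear order of growth is sharp. In every dimension, Millson \cite{Millson} found closed congruence hyperbolic manifolds containing a non-separating embedded totally geodesic hypersurface, and hence with $b_1>0$. These manifolds have $\lambda_1\geq\frac{2n-3}{4}$ for $n\geq3$ by Burger--Sarnak \cite{BS}. Using Arthur's classification, Bergeron--Clozel \cite{BC} improve this to $\lambda_1\geq n-2$ for $n\geq4$. Therefore, for $n\geq 64$,
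\[
\frac{2n-3}{4}\leq\sup\{\,\lambda_1(M)\,:\,\dim M=n,\ b_1(M)>0\,\}\leq16n.
\]

\underline{4.} We do not settle the problem (\ref{eq:optimal}) for all closed hyperbolic manifolds. Our main argument needs a harmonic one-form. The next two theorems reach two further classes, in which $b_1(M)$ may vanish.

\begin{thm}\label{thm:covers}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq64$. If some connected cover of $M$ of degree $k$ has positive first Betti number, then
\[
\lambda_1(M)<740\,k^3n.
\]
\end{thm}

For example, if $\lambda_1(M)\geq\frac15n^2$, then every cover of $M$ of degree at most $\frac1{16}n^{1/3}$ has $b_1=0$.

\begin{thm}\label{thm:hypersurface}
There are absolute constants $c,C,n_0>0$ with the following property. If a closed hyperbolic manifold $M$ of dimension $n\geq n_0$ contains a closed embedded totally geodesic hypersurface, then
\[
\lambda_1(M)\leq n-2+Ce^{-cn}.
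\]
\end{thm}

By point \underline{3}, only the exponentially small term can be improved. Theorem \ref{thm:hypersurface} applies to the non-arithmetic manifolds built by gluing along totally geodesic hypersurfaces in \cite{GPS,Agol,BT,Raimbault,GL}, however the pieces are arranged.

\underline{Remark.} Here is the idea of the proof of Theorem \ref{thm:main}. Let $\omega$ be a harmonic one-form and let $P$ be the square of the symmetric matrix $\nabla\omega$. A Riccati equation expresses $\|P\|^2$ in terms of the scalar function $|\omega|^2$. It shows that about half of the non-parallel part of $P$ is made of Hessians of eigenfunctions, and these have frequency above $\lambda_1$ (\S\ref{sec:scalar}). The Codazzi equation shows that the non-parallel part is not negligible (\S\ref{sec:lower}). A Bochner formula shows that little of it can have frequency much larger than $n$ (\S\ref{sec:upper}). These three statements are incompatible if $\lambda_1\geq16n$.

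\subsection{Related works}

\textbf{The bootstrap.} Bounding eigenvalues by means of identities between quartic integrals, together with positivity, is the method of Bonifacio--Hinterbichler \cite{BH}, Bonifacio \cite{Bonifacio} and Kravchuk--Maz\'a\v{c}--Pal \cite{KMP}. Our proof of Theorem \ref{thm:main} is of this type. The closest earlier result is due to Bonifacio--Maz\'a\v{c}--Pal \cite[Thm. 1.1]{BMP}, who bound $\lambda_1$ for closed hyperbolic $3$-orbifolds with $b_1>0$. There are two main differences.
\begin{itemize}
\item In dimensions two and three the problem is to bound $\lambda_1$ by a constant above the bottom of the spectrum of the universal cover. Here the same hypothesis forces an eigenvalue far below it.
\item We replace the numerical search for a positive functional by pointwise positivity of a few matrix fields. This makes the dependence on $n$ explicit, and the proof can be checked by hand.
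\end{itemize}

\textbf{Isoparametric hypersurfaces.} If $|\omega|$ were constant, the leaves of $\ker\omega$ would be parallel minimal hypersurfaces. Such families are analyzed by playing the Riccati equation against the Codazzi equation, an idea of Cartan \cite{Cartan}. One may read \S\S\ref{sec:scalar}--\ref{sec:lower} as an integrated form of that argument.

\textbf{Totally geodesic hypersurfaces.} The role of the eigenvalue $n-2$ for deep congruence covers is known from Burger--Li--Sarnak \cite{BLS}. The point of Theorem \ref{thm:hypersurface} is that in high dimension no cover is needed. Its proof uses the disjoint shadows that underlie Basmajian's identity \cite{Basmajian}.

\subsection*{Notation}

Manifolds are connected unless they are hypersurfaces, and need not be orientable. The metric is $g$, and $\Delta\eqdf\nabla^*\nabla\geq0$ is the connection Laplacian on tensor fields of any type. Components refer to a local orthonormal frame, and repeated indices are summed. We treat symmetric $2$-tensors as matrices, with $(\dv A)_c\eqdf\nabla_aA_{ac}$. Pointwise norms are written $|\cdot|$, while $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(M)$.

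\section{Set up}\label{sec:setup}

Let $M$ be a closed hyperbolic manifold of dimension $n\geq3$. Covariant derivatives commute according to
\begin{equation}\label{eq:commute}
[\nabla_a,\nabla_b]V_c=\delta_{bc}V_a-\delta_{ac}V_b,
\end{equation}
with one such pair of terms for each index of a general tensor.

Let $\varphi$ be a locally defined smooth function and $H\eqdf\nabla^2\varphi$, so that $\tr H=-\Delta\varphi$. Then
\begin{align}
\nabla_aH_{bc}-\nabla_bH_{ac}&=\delta_{bc}\nabla_a\varphi-\delta_{ac}\nabla_b\varphi,\label{eq:codazzi}\\
\dv H&=-\nabla\Delta\varphi-(n-1)\nabla\varphi,\label{eq:divH}\\
\Delta H&=\nabla^2\Delta\varphi+2nH+2(\Delta\varphi)g.\label{eq:lapH}
\end{align}
Indeed, (\ref{eq:codazzi}) is (\ref{eq:commute}) applied to $\nabla\varphi$, and (\ref{eq:divH}) is its contraction. For (\ref{eq:lapH}), apply $\nabla_a$ to (\ref{eq:codazzi}) and use
\[
\nabla_a\nabla_bH_{ac}=\nabla_b(\dv H)_c-nH_{bc}+\delta_{bc}\tr H,
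\]
which follows from (\ref{eq:commute}).

Let $\varphi_0,\varphi_1,\ldots$ be an orthonormal basis of real eigenfunctions, with eigenvalues $0=\lambda_0<\lambda_1\leq\cdots$. Their traceless Hessians are
\[
H_j\eqdf\nabla^2\varphi_j+\frac{\lambda_j}{n}\varphi_jg.
\]
From (\ref{eq:lapH}) and (\ref{eq:divH}) we get the standard formulas (cf. \cite[\S3]{Bonifacio})
\begin{equation}\label{eq:Hj}
\Delta H_j=(\lambda_j+2n)H_j,\qquad\langle H_i,H_j\rangle=\delta_{ij}\,\frac{n-1}{n}\lambda_j(\lambda_j+n).
\end{equation}
We also have $\Delta(\varphi_jg)=\lambda_j\varphi_jg$.

Until the end of \S\ref{sec:upper} we assume $b_1(M)>0$ and fix a non-zero real harmonic one-form $\omega$. Locally $\omega$ is the differential of a harmonic function. So $S\eqdf\nabla\omega$ is symmetric and traceless, and (\ref{eq:divH}), (\ref{eq:lapH}) give
\begin{equation}\label{eq:S}
\Delta\omega=-\dv S=(n-1)\omega,\qquad\Delta S=2nS.
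\end{equation}
Let $Y_a$ be the symmetric matrix $\nabla_aS$, with entries $Y_{abc}$. By (\ref{eq:codazzi}),
\begin{equation}\label{eq:W}
W_{abc}\eqdf Y_{abc}-\omega_a\delta_{bc}\quad\text{is symmetric in all three indices.}
\end{equation}
We write $W_a\eqdf Y_a-\omega_ag$ and $\nabla_\omega\eqdf\omega_a\nabla_a$. The main objects are
\[
f\eqdf\tfrac12|\omega|^2,\qquad P\eqdf S^2,\qquad Q\eqdf Y_aY_a.
\]
The matrices $P$ and $Q$ are positive semidefinite at every point. Let
\[
c_j\eqdf\langle f,\varphi_j\rangle,
\]
and note that $c_0\neq0$.

Finally, let $\nu$ be the spectral measure of $P$ for the operator $\Delta/n$ on symmetric $2$-tensors. This is the finite positive measure on $[0,\infty)$ with
\[
\int h(y)\,d\nu(y)=\langle h(\Delta/n)P,P\rangle.
\]
As $P$ is smooth, all moments of $\nu$ are finite and all eigenfunction expansions below converge absolutely.

\section{Pointwise identities}\label{sec:identities}

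\begin{lem}\label{lem:P}
We have $\nabla f=S\omega$ and
\begin{align}
\tr P&=2(n-1)f-\Delta f,\label{eq:trP}\\
\dv P&=\nabla\big(f-\tfrac12\Delta f\big),\label{eq:divP}\\
\nabla_\omega S&=\nabla^2f-P+|\omega|^2g-\omega\otimes\omega,\label{eq:riccati}\\
\Delta P&=4nP-2Q.\label{eq:lapP}
\end{align}
Moreover,
\begin{equation}\label{eq:orth}
\langle\nabla_\omega S,P\rangle=0.
\end{equation}
\end{lem}

\begin{proof}
The formula for $\nabla f$, and (\ref{eq:trP}) and (\ref{eq:lapP}), follow from the product rule and (\ref{eq:S}). By (\ref{eq:W}) and $\tr S=0$,
\[
S_{ab}Y_{abc}=S_{ab}\big(Y_{cab}+\omega_a\delta_{bc}-\omega_c\delta_{ab}\big)=\tfrac12\nabla_c\tr P+\nabla_cf.
\]
Adding $(\dv S)_bS_{bc}=-(n-1)\nabla_cf$ and using (\ref{eq:trP}) gives (\ref{eq:divP}).

Differentiating $\nabla f=S\omega$ gives
\begin{equation}\label{eq:hessf}
\omega_aY_{bac}=(\nabla^2f-P)_{bc}.
\end{equation}
Since $Y_{abc}=Y_{bac}+\omega_a\delta_{bc}-\omega_b\delta_{ac}$, this proves (\ref{eq:riccati}).

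Lastly, $\tr(P\,\nabla_\omega S)=\frac13\nabla_\omega\tr(S^3)$. This has integral zero because $\omega$ is divergence free.
\end{proof}

\begin{lem}\label{lem:Q}
There is a pointwise positive semidefinite tensor $R$ such that
\[
\Delta Q=6(n+1)Q+(4n-8)\nabla^2f-R.
\]
\end{lem}

\begin{proof}
We first compute $\Delta Y$ from
\[
\nabla_d\nabla_d\nabla_aS=\nabla_a\nabla_d\nabla_dS+[\nabla_d,\nabla_a]\nabla_dS+\nabla_d[\nabla_d,\nabla_a]S.
\]
By (\ref{eq:S}) and (\ref{eq:commute}), the $bc$ entries of the three terms on the right are
\[
-2nY_{abc},\qquad-(n-1)Y_{abc}+Z_{abc},\qquad Z_{abc},
\]
where
\begin{align*}
Z_{abc}&\eqdf\delta_{ab}(\dv S)_c+\delta_{ac}(\dv S)_b-Y_{bac}-Y_{cab}\\
&=-2Y_{abc}+2\omega_a\delta_{bc}-n(\delta_{ab}\omega_c+\delta_{ac}\omega_b).
\end{align*}
The second line uses (\ref{eq:S}) and (\ref{eq:W}). Hence
\[
(\Delta Y)_{abc}=3(n+1)Y_{abc}-4\omega_a\delta_{bc}+2n(\delta_{ab}\omega_c+\delta_{ac}\omega_b).
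\]
Contracting with $Y$, and using (\ref{eq:hessf}) and (\ref{eq:S}), gives
\[
(\Delta Y)_{abe}Y_{aec}=\Big(3(n+1)Q-4\nabla_\omega S+2n\big(\nabla^2f-P-(n-1)\omega\otimes\omega\big)\Big)_{bc}.
\]
The right hand side is symmetric in $b$ and $c$. By the product rule, $\Delta Q$ is twice this tensor, minus $2R_0$, where
\[
(R_0)_{bc}\eqdf\nabla_dY_{abe}\,\nabla_dY_{ace}
\]
is positive semidefinite. Substituting (\ref{eq:riccati}) for $\nabla_\omega S$ gives the claim with
\[
R\eqdf(4n-8)P+\big(4n(n-1)-8\big)\,\omega\otimes\omega+8|\omega|^2g+2R_0.\qedhere
\]
\end{proof}

\section{The scalar part of \texorpdfstring{$P$}{P}}\label{sec:scalar}

In this section we show that a large spectral gap places much of $\nu$ either at $0$ or far from $0$.

Equations (\ref{eq:trP}) and (\ref{eq:divP}) give
\begin{equation}\label{eq:Pg}
\langle P,\varphi_jg\rangle=\big(2(n-1)-\lambda_j\big)c_j,\qquad\langle P,\nabla^2\varphi_j\rangle=\big(\tfrac12\lambda_j^2-\lambda_j\big)c_j,
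\end{equation}
and therefore
\begin{equation}\label{eq:PH}
\langle P,H_j\rangle=\frac{n-2}{2n}\,\lambda_j(\lambda_j+2)\,c_j.
\end{equation}
These pairings see only part of $P$. The key point is that the whole norm of $P$ is also determined by the $c_j$.

\begin{lem}\label{lem:norm}
Let $T\eqdf\int_M|\omega|^2\tr P$. Then
\[
T=\sum_{j\geq0}\big(4(n-1)-2\lambda_j\big)c_j^2,\qquad\|P\|^2=\sum_{j\geq0}\Big(\tfrac12\lambda_j^2-4\lambda_j+4(n-1)\Big)c_j^2.
\]
\end{lem}

\begin{proof}
The first formula follows from (\ref{eq:trP}). Pairing (\ref{eq:riccati}) with $P$ and using (\ref{eq:orth}) gives
\[
\|P\|^2=\langle\nabla^2f,P\rangle+T-\langle\omega\otimes\omega,P\rangle.
\]
By (\ref{eq:Pg}), the first term is $\sum_j(\frac12\lambda_j^2-\lambda_j)c_j^2$. We also have
\[
\langle\omega\otimes\omega,P\rangle=\|S\omega\|^2=\|\nabla f\|^2=\sum_j\lambda_jc_j^2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:mass}
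Suppose that $n\geq64$ and $\lambda_1\geq16n$. Let
\[
m_0\eqdf\nu(\{0\}),\qquad m_1\eqdf\nu\big([18,\infty)\big).
\]
Then $m_0>0$ and
\[
\int d\nu\leq\frac{64}{63}m_0+\frac94m_1.
\]
\end{prop}

\begin{proof}
The tensor $\varphi_0g$ is in the kernel of $\Delta$ and has squared norm $n$. So (\ref{eq:Pg}) gives
\[
m_0\geq\frac{4(n-1)^2}{n}c_0^2>0.
\]
By (\ref{eq:Hj}), the $H_j$ with $j\geq1$ are non-zero orthogonal eigentensors with eigenvalues at least $18n$. Bessel's inequality and (\ref{eq:PH}) give
\[
m_1\geq\sum_{j\geq1}\frac{\langle P,H_j\rangle^2}{\|H_j\|^2}=\sum_{j\geq1}\frac{(n-2)^2}{4n(n-1)}\cdot\frac{\lambda_j}{\lambda_j+n}\cdot(\lambda_j+2)^2c_j^2.
\]
Here $\frac{(n-2)^2}{n(n-1)}\geq1-\frac3n\geq\frac{61}{64}$ and $\frac{\lambda_j}{\lambda_j+n}\geq\frac{16}{17}$. Since $\frac14\cdot\frac{61}{64}\cdot\frac{16}{17}>\frac29$, we obtain
\[
m_1\geq\frac29\sum_{j\geq1}\lambda_j^2c_j^2.
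\]
Finally, $\lambda_j\geq n-1$ for $j\geq1$, so Lemma \ref{lem:norm} gives
\[
\int d\nu=\|P\|^2\leq4(n-1)c_0^2+\frac12\sum_{j\geq1}\lambda_j^2c_j^2\leq\frac{n}{n-1}m_0+\frac94m_1.\qedhere
\]
\end{proof}

\section{A lower bound on frequency}\label{sec:lower}

We now use the symmetry of $W$ to show that $P$ is far from parallel.

\begin{prop}\label{prop:lower}
If $\lambda_1\geq4$, then
\[
\int\Big(y-\frac43+\frac2n\Big)\,d\nu(y)\geq0.
\]
\end{prop}

\begin{proof}
At a given point, choose a frame in which $S$ is diagonal with entries $s_1,\ldots,s_n$. Since $W_{abc}^2$ is symmetric in its indices, we can average over their permutations to get
\begin{align}
\sum_a|SW_a+W_aS|^2&=\sum_{a,b,c}(s_b+s_c)^2W_{abc}^2\nonumber\\
&=\frac13\sum_{a,b,c}\Big(s_a^2+s_b^2+s_c^2+(s_a+s_b+s_c)^2\Big)W_{abc}^2\nonumber\\
&\geq\sum_{a,b,c}s_b^2W_{abc}^2=\tr(P\,W_aW_a).\label{eq:pointwise}
\end{align}
We integrate both sides over $M$.

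On the left, $SW_a+W_aS=\nabla_aP-2\omega_aS$. The cross term vanishes after integration, because $\langle\nabla_\omega P,S\rangle=2\langle\nabla_\omega S,P\rangle=0$ by (\ref{eq:orth}). So the left side integrates to $\|\nabla P\|^2+4T$.

On the right, $W_aW_a=Q-2\nabla_\omega S+|\omega|^2g$. By (\ref{eq:orth}) and (\ref{eq:lapP}), the right side integrates to
\[
\langle P,Q\rangle+T=2n\|P\|^2-\tfrac12\|\nabla P\|^2+T.
\]
Thus (\ref{eq:pointwise}) gives
\[
\tfrac32\|\nabla P\|^2\geq2n\|P\|^2-3T.
\]
By Lemma \ref{lem:norm} and $\lambda_1\geq4$,
\[
\|P\|^2-T=\sum_j\big(\tfrac12\lambda_j^2-2\lambda_j\big)c_j^2\geq0.
\]
It follows that $\|\nabla P\|^2\geq(\frac43n-2)\|P\|^2$, which is the claim.
\end{proof}

\section{An upper bound on frequency}\label{sec:upper}

Proposition \ref{prop:lower} could still be satisfied by a tiny mass at a very large value of $y$. The next inequality rules this out.

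\begin{prop}\label{prop:upper}
If $\lambda_1\geq4n$, then
\[
\int(y-4)^2\Big(6+\frac6n-y\Big)\,d\nu(y)\geq0.
\]
\end{prop}

\begin{proof}
The trace of a product of two positive semidefinite matrices is non-negative, so $\langle R,Q\rangle\geq0$. Lemma \ref{lem:Q} then gives
\begin{equation}\label{eq:Qineq}
\langle\Delta Q,Q\rangle\leq6(n+1)\|Q\|^2+(4n-8)\langle Q,\nabla^2f\rangle.
\end{equation}
We claim that $\langle Q,\nabla^2f\rangle\leq0$. By (\ref{eq:lapP}),
\begin{equation}\label{eq:QP}
Q=\big(2n-\tfrac12\Delta\big)P.
\end{equation}
Expand $\nabla^2f=\sum_{j\geq1}c_j\big(H_j-\frac{\lambda_j}{n}\varphi_jg\big)$ and use (\ref{eq:Hj}), (\ref{eq:Pg}) and (\ref{eq:PH}). This gives
\begin{align*}
\langle Q,\nabla^2f\rangle={}&\sum_{j\geq1}\Big(n-\frac{\lambda_j}{2}\Big)\frac{n-2}{2n}\,\lambda_j(\lambda_j+2)\,c_j^2\\
&-\sum_{j\geq1}\frac{\lambda_j}{n}\Big(\frac{\lambda_j}{2}-2n\Big)\big(\lambda_j-2(n-1)\big)\,c_j^2.
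\end{align*}
As $\lambda_j\geq4n$, each term of the first sum is at most zero and each term of the second sum is at least zero. This proves the claim.

Now (\ref{eq:Qineq}) says that $\langle(6(n+1)-\Delta)Q,Q\rangle\geq0$. By (\ref{eq:QP}), this quantity is $\frac14n^3$ times the integral in the statement.
\end{proof}

\section{Collars of totally geodesic hypersurfaces}\label{sec:collars}

This section is independent of the previous ones. Let $M=\Gamma\backslash\HH^n$ be closed, $n\geq3$, and let $\Sigma\subset M$ be a closed embedded totally geodesic hypersurface, possibly one-sided. Let $N$ be the unit normal bundle of $\Sigma$ and $A$ its $(n-1)$-dimensional volume. For $v\in N$ let
\[
\ell(v)\eqdf\sup\{\,t\geq0\,:\,d(\exp(tv),\Sigma)=t\,\}.
\]
In normal coordinates about $\Sigma$, for any measurable $h\geq0$,
\begin{equation}\label{eq:fermi}
\int_Mh\big(d(x,\Sigma)\big)\,dx=\int_N\int_0^{\ell(v)}h(t)\cosh^{n-1}t\,dt\,dv.
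\end{equation}
The minimum of $\ell$ can be arbitrarily small. However, in high dimension $\ell$ is rarely small.

\begin{prop}\label{prop:collar}
Let $r>0$ satisfy $\theta\eqdf2\tanh r<1$. Then
\[
\vol\{\,v\in N\,:\,\ell(v)<r\,\}\leq\theta^{n-2}A.
\]
\end{prop}

\begin{proof}
The lifts of $\Sigma$ form a locally finite family of hyperplanes in $\HH^n$, any two of which are at positive distance. Fix a lift $\Pi$ and a side of it. Call another lift $\Pi'$ \emph{adjacent} if it lies on this side and no lift separates it from $\Pi$. Its \emph{shadow} is the set of points of $\Pi$ whose normal ray, on the chosen side, meets $\Pi'$.

The half-spaces cut off by the adjacent lifts are pairwise disjoint, and a ray that enters one of them never leaves it. So the shadows are pairwise disjoint.

Let $\Pi'$ be adjacent, at distance $d$ from $\Pi$. For $p\in\Pi$, let $s$ be the distance from $p$ to the foot of the common perpendicular. Let $x$ be the point at height $t$ on the normal ray from $p$. The signed distance $\rho$ from $x$ to $\Pi'$, positive on the side of $\Pi$, satisfies
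\begin{equation}\label{eq:trig}
\sinh\rho=\cosh t\cosh s\sinh d-\sinh t\cosh d.
\end{equation}
Setting $\rho=0$ shows that the shadow of $\Pi'$ is the ball $\{\cosh s<\coth d\}$.

Suppose that the normal vector $v$ at $p$ has $\ell(v)=t<r$. Then the open ball of radius $t$ about $x$ meets no lift, and its closure touches both $\Pi$ and some other lift $\Pi'$. This $\Pi'$ is adjacent. Setting $\rho=t$ in (\ref{eq:trig}) gives
\[
\cosh s=\tanh t\,\coth\tfrac d2<\theta\coth d,
\]
because $\coth\frac d2\leq2\coth d$. So $p$ lies in a smaller ball concentric with the shadow of $\Pi'$.

The volume of the ball $\{\cosh s<z\}$ in $\HH^{n-1}$ is a constant multiple of $\int_1^z(u^2-1)^{(n-3)/2}\,du$. The substitution $u=\theta u'$ shows that replacing $z$ by $\theta z$ multiplies this by at most $\theta^{n-2}$, or else makes the ball empty. Hence the smaller ball fills at most a proportion $\theta^{n-2}$ of the shadow.

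Now let $\Pi$ and its side vary. The shadows form a disjoint $\Gamma$-invariant family in the unit normal bundle of the union of the lifts. An element of $\Gamma$ that preserves a shadow fixes its center, and so is trivial. Representatives of the orbits of shadows therefore embed disjointly in $N$, and summing over them proves the proposition.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:covers} and \ref{thm:hypersurface}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $n\geq64$, $b_1(M)>0$ and $\lambda_1\geq16n$. We have $\frac43-\frac2n\geq1.3$ and $6+\frac6n\leq6.1$. So Propositions \ref{prop:lower} and \ref{prop:upper} imply
\[
\int\Big((y-4)^2(6.1-y)+82.8\,(y-1.3)\Big)\,d\nu(y)\geq0.
\]
The integrand is
\[
-y^3+14.1y^2+18y-10.04=579.96-q(y),\qquad q(y)\eqdf(y-10)^2(y+5.9).
\]
The polynomial $q$ is non-negative on $[0,\infty)$ and increasing on $[10,\infty)$, with $q(0)=590$ and $q(18)>1529$. By Proposition \ref{prop:mass},
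\begin{align*}
590\,m_0+1529\,m_1\leq\int q\,d\nu\leq580\int d\nu&\leq580\Big(\frac{64}{63}m_0+\frac94m_1\Big)\\
&\leq589.3\,m_0+1305\,m_1.
\end{align*}
This is impossible, since $m_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Let $M'$ be the cover. Theorem \ref{thm:main} gives $\lambda_1(M')<16n$. Proposition \ref{prop:cover} with $K=n-1$ then gives
\[
\lambda_1(M)\leq46k^3\cdot16n+3n<740\,k^3n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hypersurface}]
We use the notation of \S\ref{sec:collars} with $r\eqdf\frac12$, so that $\theta<0.93$. Let $\delta\eqdf\theta^{n-2}$ and
\[
w(t)\eqdf\cosh^{n-1}t,\qquad\psi(t)\eqdf\cosh^{2-n}t,\qquad\chi\eqdf\max(\psi-\psi(r),0).
\]
Then $w\psi=\cosh t$ and $-(w\psi')'=(n-2)w\psi$. Since $\cosh t\leq e^{t^2/2}$,
\[
I\eqdf\int_0^r\psi^2w\,dt\geq\int_0^re^{-nt^2/2}\,dt\gg n^{-1/2}.
\]

Our test function is $u(x)\eqdf\chi(d(x,\Sigma))$, which is Lipschitz. By (\ref{eq:fermi}) and integration by parts,
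\[
\int_M|\nabla u|^2\leq A\int_0^r(\chi')^2w\,dt=(n-2)A\int_0^r\chi\psi w\,dt\leq(n-2)AI.
\]
By (\ref{eq:fermi}) and Proposition \ref{prop:collar},
\begin{gather*}
\int_Mu^2\geq(1-\delta)A\big(I-2\psi(r)\sinh r\big),\qquad\int_Mu\leq A\sinh r,\\
\vol(M)\geq(1-\delta)A\int_0^rw\,dt.
\end{gather*}
The numbers $\delta$, $\psi(r)$ and $\big(\int_0^rw\,dt\big)^{-1}$ are all exponentially small in $n$. So for some absolute $c'>0$,
\[
\int_Mu^2-\frac{1}{\vol(M)}\Big(\int_Mu\Big)^2\geq AI\big(1-O(e^{-c'n})\big).
\]
For large $n$, the variational characterization of $\lambda_1$ now gives
\[
\lambda_1(M)\leq(n-2)\big(1+O(e^{-c'n})\big),
\]
and the theorem follows with $c=c'/2$.
\end{proof}

\appendix

\section{Spectral gaps of covers of small degree}

A small eigenvalue of a cover need not descend to the base. The following proposition shows that it still forces a small eigenvalue of the base, with constants that do not involve the dimension. It is in the spirit of Ledoux's dimension-free form of Buser's inequality \cite{Ledoux}, but the proof is direct.

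\begin{prop}\label{prop:cover}
Let $M$ be a closed Riemannian manifold with Ricci curvature at least $-K$, where $K\geq0$. Let $M'\to M$ be a connected Riemannian cover of degree $k$. Then
\[
\lambda_1(M)\leq46\,k^3\lambda_1(M')+3K.
\]
\end{prop}

\begin{proof}
Scale the volume measure so that $M$ has mass $1$ and $M'$ has mass $k$. Write $\Lambda\eqdf\lambda_1(M)$ and $\lambda\eqdf\lambda_1(M')$. Let $\varphi$ be a real $\lambda$-eigenfunction on $M'$ with $\int_{M'}\varphi^2=k$.

For $x\in M$, let $u_1(x)\leq\cdots\leq u_k(x)$ be the values of $\varphi$ on the fiber over $x$, and let
\[
G(x)\eqdf\Big(\sum_{x'\mapsto x}|\nabla\varphi(x')|^2\Big)^{1/2}.
\]
These are Lipschitz functions on $M$, and $\int_MG^2=k\lambda$. Almost everywhere,
\[
\sum_i|\nabla u_i|^2=G^2,\qquad|\nabla G|^2\leq\sum_{x'\mapsto x}|\nabla^2\varphi(x')|^2.
\]
Bochner's formula gives $\int_{M'}|\nabla^2\varphi|^2\leq k\lambda(\lambda+K)$. So the Poincar\'e inequality on $M$ yields
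\begin{equation}\label{eq:variances}
\sum_i\Var(u_i)\leq\frac{k\lambda}{\Lambda},\qquad\Var(G)\leq\frac{k\lambda(\lambda+K)}{\Lambda}.
\end{equation}

Let $\bar u_i$ be the mean of $u_i$. Let $J\subset\mathbb{R}$ be the union of the $k$ intervals $[\bar u_i-\frac1{4k},\bar u_i+\frac1{4k}]$, which has length at most $\frac12$. Let $E\subset M$ be the set where some $u_i$ lies outside $J$. By Chebyshev's inequality and (\ref{eq:variances}), $E$ has mass at most $16k^3\lambda/\Lambda$. The square of the mean of $G$ is at most $k\lambda$, so
\begin{equation}\label{eq:onE}
\int_EG^2\leq2k\lambda\cdot\frac{16k^3\lambda}{\Lambda}+2\Var(G)\leq\frac{2k\lambda\,(17k^3\lambda+K)}{\Lambda}.
\end{equation}

Choose a piecewise linear function $\eta$ on $\mathbb{R}$ with $\eta'=\mathbf{1}_J$ and $|\eta|\leq\frac14$. Testing the eigenvalue equation against $\eta(\varphi)$ gives
\begin{equation}\label{eq:offE}
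\int_{M\setminus E}G^2\leq\int_{M'}\mathbf{1}_J(\varphi)|\nabla\varphi|^2=\lambda\int_{M'}\eta(\varphi)\varphi\leq\frac{k\lambda}{4}.
\end{equation}
The left hand sides of (\ref{eq:onE}) and (\ref{eq:offE}) add up to $k\lambda$. Hence $\Lambda\leq\frac83(17k^3\lambda+K)$, which implies the stated bound.
\end{proof}

\end{document}
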